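\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{declaration}[theorem]{Declaration}
\newlist{parts}{enumerate}{1}
\setlist[parts]{label=(\alph*)}
\newlist{steps}{enumerate}{1}
\setlist[steps]{label=\arabic*$^\circ$,leftmargin=*}
\newenvironment{stepproof}{\begin{proof}\hfill\begin{steps}}{\qedhere\end{steps}\end{proof}}

\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\supp}{supp}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathsf T}
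\newcommand{\ZFC}{\mathsf{ZFC}}

\title{Magidor--Malitz Logic at All the $\aleph_n$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the logic with the Magidor--Malitz quantifiers of all arities, interpreted at all the cardinals $\aleph_1,\aleph_2,\dots$ simultaneously, is consistently countably compact and recursively axiomatizable. In the same universe, its infinitary version satisfies a completeness theorem. In particular, the $L_{\omega_1\omega}$-sentences with a model of size $\aleph_n$ form an analytic set, and no cardinal-preserving extension gives such a model to a sentence that lacked one. The universe is a forcing extension of $L$. The forcing uses finite side conditions made of models of infinitely many sizes.
\end{abstract}
\tableofcontents

\section{Introduction}

For a logic that can speak about uncountable sets, compactness and completeness are usually questions of set theory. The strongest classical results of this kind concern the quantifiers of Magidor and Malitz, which assert the existence of large homogeneous sets.

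\begin{definition}
Let $k,n\geq1$. The formula $Q^n_kx_1\dots x_n\,\phi$ holds in a structure iff there exists a subset $Y$ of size $\aleph_k$ such that $\phi$ holds of every $n$-tuple of distinct elements of $Y$. We denote by $\LL$ the extension of first-order logic by all the quantifiers $Q_k^n$, and by $\LL_{\omega_1}$ the corresponding extension of $L_{\omega_1\omega}$. Vocabularies are countable.
\end{definition}

Thus $Q^1_k$ says that there are at least $\aleph_k$ many objects. With $Q^2_k$, one can say that a tree is $\aleph_k$-Suslin. With several indices $k$, one can say, for instance, that a poset of size $\aleph_5$ satisfies the countable chain condition.

The situation at a single cardinal is well understood. Magidor and Malitz proved from $\diamondsuit$ that the logic with the quantifiers $Q_1^n$ is countably compact and axiomatizable.\footnote{\cite{MM77}.} Shelah obtained the analogue at higher successor cardinals from suitable diamonds.\footnote{See \cite{She83,HLS93}.} Some hypothesis is necessary. Countable compactness can fail for $Q^2_1$ alone, and it can fail for the cardinality quantifiers $Q^1_k$ taken together.\footnote{See \cite{AS93} and \cite{She05}, respectively, and the discussion in \cite{SV06}.}

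As far as we know, the published positive results on these quantifiers in arity above one treat one cardinal at a time. This leaves the problem of whether the whole logic $\LL$ can be countably compact or axiomatizable. We answer both questions.

\begin{theorem}\label{A}
There exists a cardinal-preserving poset $\PP\in L$ such that in $L^\PP$, the following holds.
\begin{parts}
\item Every finitely satisfiable countable $\LL$-theory has a model.
\item The set of valid $\LL$-sentences (in a recursive vocabulary) is recursively enumerable.
\end{parts}
\end{theorem}

Hence, the countable compactness of $\LL$ is independent of $\ZFC$.

There is a parallel problem for infinitary sentences. By Keisler's completeness theorem,\footnote{\cite{Kei70}.} having a model of size $\aleph_1$ is an analytic, and therefore absolute, property of an $L_{\omega_1\omega}$-sentence. Absoluteness fails at $\aleph_2,\aleph_3,\dots$ and at $\aleph_\omega$.\footnote{See \cite{FHK13,MS18}.} One can still ask for a single universe which has all the models that could exist. The universe $L$ will not do, since a sentence can say that the elements of a model code distinct reals. Our extension of $L$ does.

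\begin{theorem}\label{B}
The following holds in $L^\PP$.
\begin{parts}
\item The set of codes of satisfiable $\LL_{\omega_1}$-sentences is $\Sigma^1_1$.
\item If an $\LL_{\omega_1}$-sentence has a model in some outer model with the same $\aleph_n$'s, then it has a model.
\end{parts}
\end{theorem}

Both theorems follow from one statement about models of set theory. In Section \ref{stat} we introduce a recursive theory $\TT$, which holds in $H_\theta$ for large $\theta$ whenever $L$ computes every $\omega_n$ correctly.

\begin{definition}
Let $M\models\TT$, $R\in M$, and $n\geq 1$. A set $Y\subseteq M$ is \emph{$(R,n)$-homogeneous} iff $M\models(y_1,\dots,y_n)\in R$ for all distinct $y_1,\dots,y_n\in Y$. The model $M$ is \emph{correct} iff for all $R\in M$ and $k,n\geq1$, such a set of size $\aleph_k$ exists if and only if $M$ satisfies that there is one.
\end{definition}

\begin{theorem}\label{C}
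In $L^\PP$, every countable model of $\TT$ has a correct elementary extension with no new natural numbers.
\end{theorem}

Elementary extensions of this sort at $\aleph_1$, and their use in proving completeness theorems, go back to Keisler--Morley and Hutchinson.\footnote{\cite{KM68,Hut76}.} Ours is a generic ultrapower in the manner of Woodin's stationary tower.\footnote{See \cite{Lar04}.} A condition has a side condition, which is a finite configuration of elementary submodels. Its working part is a stationary set, in the sense of the given model $M$, of configurations with the same shape. We preserve cardinals by Todor\v cevi\'c's method of amalgamating a condition with a reflected copy of itself,\footnote{\cite{Tod84}. Iterations in which side conditions are shared by finitely supported working parts appear in \cite{AM15,Nee14}.} and we perform each amalgamation both in $L$ and inside $M$.

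For this to work, the shape of an amalgam must be determined by the shape of its pieces. For models of two sizes, such an analysis can be extracted from the work of Neeman,\footnote{\cite{Nee14}. Lemmas \ref{gaps} and \ref{add} below are analogues of his description of residue gaps and of his lemma on adding a model.} whose conditions are $\in$-chains closed under intersections. With many sizes, closing under intersections need not produce a chain. We therefore use enumerated models, and we close under cutting the enumerations at all the relevant ordinals. The pieces so obtained need not be elementary, but they do form chains.

The paper is arranged as follows.
\begin{description}
\item[Sec.~\ref{conf}] We define configurations and determine which parts of a configuration belong to each of its models.
\item[Sec.~\ref{amal}] We prove the amalgamation theorem, which is the main combinatorial point.
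\item[Sec.~\ref{stat}] We introduce the theory $\TT$ and stationary sets of configurations.
\item[Sec.~\ref{poset}] We define $\PP$ and show that it preserves cardinals.
\item[Sec.~\ref{ult}] We construct the ultrapowers and prove Theorem \ref{C}.
\item[Sec.~\ref{logic}] We deduce Theorems \ref{A} and \ref{B}.
\end{description}

\section{The Notion of a Configuration}\label{conf}

\begin{declaration}
In Sections \ref{conf} and \ref{amal}, we work in $L$. The notions defined there keep their meaning in $L$ throughout the paper.
\end{declaration}

\begin{notation}
We set $\kappa_l:=\omega_l$ for $l<\omega$ and $\kappa_\omega:=\omega_{\omega+1}$. For $l\leq\omega$, we set $K_l:=L_{\kappa_l}=H_{\kappa_l}$. We write $K$ for $K_\omega$.
\end{notation}

\begin{definition}
Let $k<\omega$. A \emph{$k$-model} is an $X\prec K$ of size $\kappa_k$ which includes $\kappa_k$ and is closed under sequences of length less than $\kappa_k$.
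\end{definition}

A $k$-model includes each of its elements of size at most $\kappa_k$. In particular, it includes $K_l$ for $l\leq k$.

\begin{definition}
\hfill
\begin{parts}
\item A \emph{string} is a triple $t=(j,\beta,f)$, where $j<\omega$, $\beta<\kappa_j$, and $f$ is a sequence of length at most $\kappa_j$. We call $j$ the \emph{type} and $\beta$ the \emph{onset} of $t$. We write $\lh(t)$ for the length of $f$, $t(\alpha)$ for $f(\alpha)$, and $t\rest\eta$ for $(j,\beta,f\rest\eta)$.
\item A \emph{thread} is a string whose length is a limit ordinal above its onset.
\item The \emph{height} of a string is defined recursively as the ordinal sum
\[\hgt(t):=\sum_{\alpha<\lh(t)}(\hgt(t(\alpha))+1).\]
The height of any other set is its rank.
\end{parts}
\end{definition}

We have that $\hgt(\alpha)=\alpha$ for ordinals $\alpha$ and that $\hgt[K_l]=\kappa_l=\hgt(K_l)$. The function $\eta\mapsto\hgt(t\rest\eta)$ is strictly increasing and continuous. In particular, heights of threads are limit ordinals.

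For $1\leq l<\omega$, we define $\tau_l:K\to K_l$ by recursion. If $x$ is a string of type less than $l$, then $\tau_l(x)$ results from applying $\tau_l$ to each entry of $x$. Otherwise, $\tau_l(x)$ is $x$ if $x\in K_l$, and $\emptyset$ if not. This map is definable over $K$ and is the identity on $K_l$. We let $\tau_\omega$ be the identity.

\begin{definition}
A \emph{node} of type $k$ is a thread $N$ of type $k$ and length $\kappa_k$ whose set of entries, denoted by $[N]$, is a $k$-model. For $k<l\leq\omega$, we set $N^l:=\tau_l(N)$.
\end{definition}

The thread $N^l$ enumerates $[N]\cap K_l$ and its proper restrictions belong to that set. Consequently, $\hgt(N^l)=\sup([N]\cap\kappa_l)$.

\begin{definition}
Suppose that $s$ is a finite sequence of nodes, possibly with repetitions. We define $S_l$ and $\bar S_l:=S_l\cup\{K_l\}$ by recursion on $l\leq\omega$. The set $S_l$ consists of all threads
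\[N^l\rest\hgt(a),\]
where $N$ is a node of $s$ of some type $j<l$, $a\in\bar S_j$, and $\hgt(a)$ exceeds the onset of $N$. We call $S_l$ the \emph{level} $l$ of $s$. The level is \emph{essential} iff $l=\omega$ or $l$ is at most the type of some node of $s$.
\end{definition}

Note that $S_0=\emptyset$. The levels of sequences named $s'$ and $u$ will be denoted by $S'_l$ and $U_l$. A thread is always considered together with its level.

The next definition attaches to each thread $t$ a set $O(t)$, which plays the role of the model that $t$ stands for. For a string $t$ and a set $A$, we write
\[t\langle A\rangle:=\{t(\hgt(x)),\ t\rest\hgt(x) : x\in A,\ \hgt(x)<\lh(t)\}.\]

\begin{definition}
A finite sequence $s$ of nodes is a \emph{configuration} iff the following holds.
\begin{parts}
\item The onset of each node of $s$ of type $j$ belongs to $\hgt[S_j]\cup\{0\}$.
\item For each essential $l$, the set $\bar S_l$ is a \emph{chain}, i.e.\ it can be listed as $t_0,\dots,t_r$ in such a way that $t_i\in O(t_{i+1})$ for all $i<r$.
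\end{parts}
Here $O$ is defined by recursion on the level. We set $O(K_l):=K_l$. If $t\in S_l$ has type $j$, then its \emph{support} is the $a\in\bar S_j$ with $\hgt(a)=\lh(t)$, and
\[O(t):=t\langle O(a)\rangle.\]
\end{definition}

By induction, $\hgt[O(t)]$ is a cofinal subset of $\hgt(t)$ and $|O(t)|=\operatorname{cf}(\hgt(t))$. Heights therefore increase strictly along a chain, so supports are unique. We order each level by height. Intervals and predecessors refer to this order.

\begin{lemma}\label{levels}
Suppose that $s$ is a configuration and that $l\geq1$ is not essential. Then $\bar S_l$ is a chain and $\tau_l$ is an order isomorphism from $S_\omega$ onto $S_l$.
\end{lemma}
\begin{proof}
All nodes of $s$ have type less than $l$, so $\tau_l[S_\omega]=S_l$. On $S_\omega$, the map $\tau_l$ preserves supports and commutes with taking entries and restrictions. Hence, $\tau_l[O(t)]=O(\tau_l(t))$.
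\end{proof}

\begin{definition}
The \emph{pattern} of a configuration $s$ consists of the following finite data:
\begin{parts}
\item the length of $s$ and the sizes of the essential levels;
\item for each $i$, the type $j$ of $s(i)$ and the position of its onset in $\hgt[S_j]\cup\{0\}$;
\item for each $i$ and each essential $l>j$, the map sending the position of $a\in\bar S_j$ to the position of $s(i)^l\rest\hgt(a)$ in $S_l$, for $\hgt(a)$ above the onset.
\end{parts}
\end{definition}

The pattern determines the supports and the restriction relation between threads. Through the level $\omega$, it also determines which entries of $s$ are equal. We now show that it determines which threads belong to which nodes.

\begin{definition}
Suppose that $s$ is a configuration and that $N$ is a node of type $k$, not necessarily in $s$. We say that $t\in\bar S_l$ is \emph{large} (for $N$) iff $\operatorname{cf}(\hgt(t))>\kappa_k$, and \emph{small} otherwise. For large $t$, we define $t^N$ by
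\[K_l^N:=N^l,\qquad t^N:=t\rest\hgt(a^N)\quad\text{if $a$ is the support of $t$}.\]
We compute $O(t^N)$ by taking $a^N$ as the support of $t^N$, and $K_k$ as that of $N^l$.
\end{definition}

This makes sense because $K_l$ is large iff $l>k$, and a thread is large iff its support is. By convention, we count $K_\omega$ and $\kappa_\omega$ as members of every $[N]$.

\begin{lemma}\label{trace}
Suppose that $t\in\bar S_l$ and all its iterated supports belong to $[N]$. Then the following holds.
\begin{parts}
\item If $t$ is small, then $O(t)\subseteq[N]$.
\item If $t$ is large, then $O(t^N)=O(t)\cap[N]$ and $\hgt(t^N)=\sup([N]\cap\hgt(t))$.
\end{parts}
\end{lemma}
\begin{proof}
For $t=K_l$, this restates the remarks on $k$-models and on $N^l$. Otherwise, let $a$ be the support of $t$. Both $O(a)$ and $O(t)$ belong to $[N]$. If $t$ is small, then $|O(t)|\leq\kappa_k$, which gives (a). If $t$ is large, then elementarity and induction give
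\[O(t)\cap[N]=t\langle O(a)\cap[N]\rangle=t\langle O(a^N)\rangle=O(t^N).\]
Taking suprema of heights on both sides gives the remaining equality.
\end{proof}

\begin{lemma}\label{gaps}
Suppose that $s$ is a configuration, $N$ is a node of $s$, and $l$ is essential. Then the following holds.
\begin{parts}
\item If $g\in S_l\cap[N]$, then the support of $g$ belongs to $[N]$.
\item If $g\in\bar S_l\cap[N]$ is large, then $g^N\in S_l$. We call the interval $[g^N,g)$ of $S_l$ a \emph{block} of $N$.
\item For $t\in\bar S_l$, we have that $t\in[N]$ iff $\hgt(t)\in[N]$ iff $t$ lies in no block of $N$.
\end{parts}
Moreover, the positions of the blocks are determined by the pattern.
\end{lemma}
\begin{stepproof}
\item We argue by induction on $l$. If $g\in S_l\cap[N]$ has support $a$, then $\hgt(a)=\lh(g)\in[N]$, so $a\in[N]$ by (c) at a lower level.

\item If $g$ is moreover large, then $a^N$ is a thread of $s$ and $\hgt(a^N)=\sup([N]\cap\lh(g))$. This exceeds the onset of $g$, which belongs to $[N]$. Hence, $g^N\in S_l$. For $g=K_l$, part (b) is immediate.

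\item For (c), we descend through $\bar S_l$, starting from $K_l$. Suppose that we have reached $g\in[N]$. If $g$ is small, its predecessor lies in $O(g)\subseteq[N]$. If $g$ is large, then by Lemma \ref{trace}, the threads in $[g^N,g)$ have heights outside $[N]$, while the predecessor of $g^N$ lies in $O(g^N)\subseteq[N]$. The course of this descent depends only on the pattern.
\end{stepproof}

\section{Amalgamation of Configurations}\label{amal}

We will build configurations by two operations. The first one puts a node on top.

\begin{lemma}\label{add}
Suppose that
\begin{parts}
\item $s$ is a configuration,
\item $N$ is a node of type $k$ with $s\in[N]$,
\item the onset of $N$ is $\max(\hgt[S_k]\cup\{0\})$.
\end{parts}
Then $u:=s\cat\langle N\rangle$ is a configuration. Its pattern can be computed from $k$ and the pattern of $s$.
\end{lemma}
\begin{stepproof}
\item For $l\leq k$, we have that $U_l=S_l$. Lemma \ref{levels} takes care of those levels which were not essential for $s$.

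\item For $l>k$, we show by induction that $\bar U_l$ is the chain obtained from $\bar S_l$ by inserting $t^N$ immediately before each large $t$.

\item By the choice of its onset, $N$ contributes only $N^l=K_l^N$. An old node of type $j$ acquires restrictions to the new heights $\hgt(a^N)$, for large $a\in\bar S_j$. Such a height exceeds the onset iff $\hgt(a)$ does. Hence, the new threads are exactly the $t^N$.

\item The predecessor of $t$ in $\bar S_l$ belongs to $O(t)\cap[N]=O(t^N)$. Also, $t^N\in O(t)$. This is clear for $t=K_l$, and otherwise it follows from $a^N\in O(a)$.
\end{stepproof}

The second operation merges a configuration with a copy lying inside one of its nodes. We first specify what the copy has to share with the original.

\begin{definition}
Suppose that $s$ is a configuration and that $N=s(i)$.
\begin{parts}
\item A thread $t\in S_l$ \emph{rests on} $N$ iff $t=N^l$ or the support $a$ of $t$ rests on $N$. For such $t$ and for finite $F\subseteq[N]$, we set $O_F(t):=F\cap K_l$ in the first case and $O_F(t):=t\langle O_F(a)\rangle$ in the second.
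\item A \emph{root} of $(s,i)$ is a pair $(\langle R_l:l\text{ essential}\rangle,F)$ such that $R_l=S_l\cap[N]$, $F$ is a finite subset of $[N]$, and each thread $t$ on an essential level that rests on $N$ has its predecessor, if any, in $O_F(t)$.
\end{parts}
\end{definition}

Since $O(t)$ is the directed union of the sets $O_F(t)$, a root exists. Every root of $(s,i)$ belongs to $[s(i)]$.

\begin{theorem}\label{twin}
Suppose that
\begin{parts}
\item $s'$ and $s$ are configurations with the same pattern,
\item $s'\in[s(i)]$,
\item $\rho$ is a root of both $(s',i)$ and $(s,i)$.
\end{parts}
Then $u:=s'\cat s$ is a configuration and $\rho$ is a root of $(u,i)$. The pattern of $u$ can be computed from $i$ and the pattern of $s$.
\end{theorem}
\begin{stepproof}
\item Let $N:=s(i)$ and $N':=s'(i)$, let $k$ be their type, and let $\rho=(\langle R_l\rangle_l,F)$. We consider only essential levels. Let $t\mapsto t'$ be the order isomorphism from $\bar S_l$ onto $\bar S_l'$. By Lemma \ref{gaps}, it fixes $R_l$ pointwise. Supports of members of $R_l$ are fixed as well, so $O$ has the same meaning on $R_l$ in $s$ and in $s'$. No member of $R_l$ rests on $N$. ``Block'' will mean a block of $N$ in $s$.

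\item For $t\in S_l$ resting on $N$, we define
\[(N^l)^{\downarrow}:=(N')^l,\qquad t^{\downarrow}:=t\rest\hgt(a^{\downarrow})\quad\text{if $t\neq N^l$ has support $a$}.\]
Taking $a^\downarrow$ as the support of $t^\downarrow$ and using $F\subseteq[N']$, we get by induction that
\[O_F(t)\subseteq O(t^\downarrow).\]
Another induction shows that the first member $t=g^N$ of a block rests on $N$ and satisfies $t^\downarrow=g^{N'}=t'$.

\item We prove by induction on $l$ that $\bar U_l$ is a chain including $\bar S_l\cup\bar S'_l$ and that the following holds.
\begin{enumerate}
\item[(A)] For $t\in\bar S_l$, the first member of $\bar U_l$ above all of $\{x\in S_l:x<t\}$ is $t^\downarrow$ if $t$ rests on $N$, and $t$ otherwise.
\item[(B)] For $t\in\bar S'_l$, the first member of $\bar U_l$ above all of $\{x\in S'_l:x<t\}$ is $t^N$ if $t$ is large, and $t$ otherwise.
\end{enumerate}
For $l\leq k$, we have that $U_l=S_l=S_l'$ and there is nothing to prove. Let us fix $l>k$.

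\item\label{union} \textbf{Claim.} $\bar S_l\cup\bar S'_l$ is a chain. It is obtained from $\bar S_l$ by placing immediately before each block $D$ its copy $D'$.

\emph{Proof.} Let $D=[g^N,g)$. The only new link is between the last member of $D'$ and $g^N$. That member precedes $g$ in $\bar S_l'$ and $s'\in[N]$, so it belongs to $O(g)\cap[N]=O(g^N)$.

\item We now list the remaining members of $U_l$. Suppose that $t\in S_l$ has support $a\in\bar S_j$. Let $J(t)$ be the set of all $c\in U_j$ which lie below $a$ and above all of $\{x\in S_j:x<a\}$. For $t\in S_l'$, we define $J'(t)$ in the same way from $S'_j$. By (A) and (B) at the level $j$,
\[J(t)=\begin{cases}[a^\downarrow,a),&a\text{ rests on }N\\ \emptyset,&\text{otherwise,}\end{cases}\qquad
J'(t)=\begin{cases}[a^N,a),&a\text{ is large}\\ \emptyset,&\text{otherwise,}\end{cases}\]
the intervals being taken in $\bar U_j$.

\item Onsets are $0$ or heights of threads of the respective configuration, so all these $c$ have heights above the onset of $t$. It follows that $U_l$ consists of $S_l\cup S'_l$ together with the threads $t\rest\hgt(c)$ for $c\in J(t)$ or $c\in J'(t)$.

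\item\label{reduce} \textbf{Claim.} Nothing is lost if we use $J(t)$ only for those $t\in S_l$ that are not first in a block, and $J'(t)$ only for $t\in S_l'-R_l$.

\emph{Proof.} Suppose first that $t=g^N$ is first in a block and that $c\in J(t)$. Then $g\neq K_l$. Let $b$ be the support of $g$ and let $D$ be the block $[b^N,b)$ of $S_j$. By (A) and (B), the interval $J(t)$ extends from the first to the last member of $D'$. Let $d$ be the least member of $D'$ with $d\geq c$, and let $t_1:=g\rest\hgt(d)$. Then $t_1\in S_l'$, and $t_1\notin R_l$ because $d\notin R_j$. We have that $t\rest\hgt(c)=t_1\rest\hgt(c)$, and either $c=d$ or $c\in J'(t_1)$.

Suppose next that $g\in R_l$ and $c\in J'(g)$. Then the support $b$ of $g$ is large. By (A), the interval $J'(g)$ extends from the first to the last member of the block $D:=[b^N,b)$ of $S_j$. Let $d$ be the least member of $D$ with $d\geq c$, and let $t_1:=g\rest\hgt(d)\in S_l$. If $c\neq d$, then $c\in J(t_1)$ and $d$ is not first in $D$. In that case, $t_1$ is not first in a block either. This proves the claim.

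\item Let $t$ be one of the threads retained in \ref{reduce}. Its predecessor in the chain of \ref{union} is its predecessor in its own configuration. Immediately before $t$, we insert the \emph{run} of the threads $t\rest\hgt(c)$, as $c$ increases through $J(t)$ or $J'(t)$, respectively. We obtain a listing of $\bar U_l$.

\item \textbf{Claim.} This listing is a chain.

\emph{Proof.} If $c$ and $d$ are consecutive in $\bar U_j$, then $c\in O(d)$, so
\[t\rest\hgt(c)\in t\langle O(d)\rangle=O(t\rest\hgt(d)).\]
This accounts for the links inside a run and for the link from the run to $t$. Let $z$ be the former predecessor of $t$ and let the run be non-empty. If $t\in S_l$, the run starts with $t^\downarrow$, and $z\in O_F(t)\subseteq O(t^\downarrow)$. If $t\in S'_l-R_l$, it starts with $t^N$, and $z\in O(t)\cap[N]=O(t^N)$. This proves the claim.

\item In particular, heights increase strictly along the listing, so it has no repetitions. The listing and the identifications made in \ref{reduce} depend only on $i$ and the pattern of $s$. They locate each restriction of each node, so they compute the pattern of $u$ at the level $l$.

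\item Let us verify (A). If $t$ is not first in a block, this follows from the description of its run; nothing is inserted before $K_l$. If $t$ is first in a block, then $t'=t^\downarrow$ is small, so nothing is inserted before $t'$, as required.

\item Let us verify (B). For $t\in S'_l-R_l$, this follows from the description of its run. If $t\in R_l\cup\{K_l\}$ is small, it has the same predecessor in $s$ and in $s'$, and nothing is inserted before it. If it is large, then the copy of the block $[t^N,t)$ is followed immediately by $t^N$. This completes the induction. The condition on onsets is inherited from $s$ and $s'$, so $u$ is a configuration.

\item It remains to see that $\rho$ is a root of $(u,i)$. Note that $u(i)=N'$. By (B), every member of $U_l-S_l'$ lies in an interval $[t^N,t)$ with $t\in\bar S_l'$ large. By Lemma \ref{trace}, it is outside $[N]$, which includes $[N']$. Hence, $U_l\cap[N']=R_l$.

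\item Let $O'_F$ be defined in $u$ with respect to $N'$, and let $x\in U_l$ rest on $N'$. We show by induction on $l$ that the predecessor of $x$ lies in $O'_F(x)$. No member of $S_l$ rests on $N'$, so there are three cases.

\textbf{Case I.} $x\in S'_l$. Then $x$ is small, so by (B), it keeps its predecessor from $s'$. We use that $\rho$ is a root of $(s',i)$.

\textbf{Case II.} $x$ is first in a run. Threads of the form $t^N$ rest on $N$ and not on $N'$, so $x=t^\downarrow$. Its predecessor lies in $O_F(t)=O'_F(t^\downarrow)$.

\textbf{Case III.} $x=t\rest\hgt(c)$ comes later in a run. Then $c$ rests on $N'$, so its predecessor $c^-$ lies in $O_F'(c)$. The predecessor of $x$ is $t\rest\hgt(c^-)\in O'_F(x)$.
\end{stepproof}

We keep a record of the operations used to build a configuration.

\begin{definition}
We define \emph{histories} $e$ and sets $C(e)$ by recursion.
\begin{parts}
\item The empty sequence is a history and $C(\emptyset):=\{\emptyset\}$.
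\item If $e$ is a history and $k<\omega$, then $e\cat\mathrm{add}(k)$ is a history. Its set consists of all $s\cat\langle N\rangle$ as in Lemma \ref{add}, with $s\in C(e)$.
\item If $e$ is a history and $i$ is less than the common length of the members of $C(e)$, then $e\cat\mathrm{twin}(i)$ is a history. Its set consists of all $s'\cat s$ as in Theorem \ref{twin}, with $s',s\in C(e)$.
\end{parts}
If $e^+$ extends $e$, then a \emph{projection} $C(e^+)\to C(e)$ is a map that undoes the additional steps. It deletes the last node at each $\mathrm{add}$, and it selects a prescribed half at each $\mathrm{twin}$.
\end{definition}

\begin{corollary}\label{rigid}
All members of $C(e)$ are configurations with the same pattern, which is a primitive recursive function of $e$. In particular, $e$ determines which entries of a member of $C(e)$ are equal.\qed
\end{corollary}

\begin{definition}
Suppose that the entry $i$ of the members of $C(e)$ has type $k$. A \emph{twin sequence} for $(e,i)$ is a sequence $\langle s_\xi:\xi<\kappa_{k+1}\rangle$ in $C(e)$ such that the pairs $(s_\xi,i)$ have a common root and $s_\xi\in[s_\eta(i)]$ for all $\xi<\eta$.\footnote{When we work outside $L$, the sequence itself need not be constructible.} We denote by $e^{i,n}$ the history $e$ followed by $n$ copies of $\mathrm{twin}(i)$.
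\end{definition}

\begin{corollary}\label{many}
The concatenation of any $2^n$ members of a twin sequence for $(e,i)$, taken in increasing order, belongs to $C(e^{i,n})$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{twin} inductively to the two halves. The common root remains a root at $i$ of every concatenation.
\end{proof}

\section{Stationary Sets of Configurations}\label{stat}

A set $Z$ of $k$-models is \emph{stationary} iff for every countable family $\FF$ of finitary functions on $K$, some member of $Z$ is closed under $\FF$. Here $Z$ and $\FF$ need not be constructible.

\begin{definition}
The theory $\TT$ consists of $\ZFC^-$\footnote{That is, $\ZFC$ without the Power Set Axiom, formulated with Collection and the Well-ordering Principle.} and the following assertions:
\begin{parts}
\item $\omega_{\omega+1}^L$ and its power set exist;
\item for all $k<\omega$, we have that $\omega_k^L=\omega_k$ and that the set of $k$-models is stationary.
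\end{parts}
\end{definition}

The results of Sections \ref{conf} and \ref{amal} are provable in $\TT$. Hence, a standard history has the same pattern in every model of $\TT$ as it has in $L$.

To find models of $\TT$, we use the strong form of Jensen's covering lemma.\footnote{See \cite[\S1]{Mit10}.} It says that if $0^\#$ does not exist, then there is a class $\mathcal C$ of constructible sets of ordinals with two properties. Every uncountable set of ordinals is included in a member of $\mathcal C$ of the same size, and $\mathcal C$ is closed under increasing unions whose length has uncountable cofinality.

\begin{lemma}\label{Htheta}
Suppose that $\omega_k^L=\omega_k$ for all $k<\omega$. Then $H_\theta\models\TT$ for all sufficiently large regular $\theta$.
\end{lemma}
\begin{stepproof}
\item The hypothesis implies that $0^\#$ does not exist. We identify $K$ with $\kappa_\omega$ by a constructible bijection and we fix $\FF$.

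\item Let $k\geq1$. We choose an increasing sequence $\langle C_\xi:\xi<\omega_k\rangle$ of members of $\mathcal C$ of size $\aleph_k$, and we let $Y_\xi\subseteq K$ correspond to $C_\xi\cap\kappa_\omega$. We arrange that $\omega_k\subseteq Y_0$ and that $Y_{\xi+1}$ includes the closure of $Y_\xi$ under $\FF$ and under Skolem functions. We also put into $Y_{\xi+1}$ all constructible sequences from $Y_\xi$ of length less than $\omega_k$. There are only $\aleph_k$ of these, since $Y_\xi$ has size $\aleph_k$ in $L$. The union of the $Y_\xi$ is constructible, so it is a $k$-model closed under $\FF$.

\item For $k=0$, take a $1$-model closed under $\FF$. In $L$, write it as the union of a continuous $\omega_1$-chain of countable elementary submodels. Some member of the chain is closed under $\FF$.
\end{stepproof}

\begin{declaration}
For the rest of this section, we work in $\TT$.
\end{declaration}

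\begin{lemma}\label{seq}
Suppose that $Z$ is a stationary set of $k$-models and that for each $X\in Z$, we are given $s_X\in C(e)$ with $[s_X(i)]=X$. Then there exists a twin sequence for $(e,i)$ consisting of configurations of the form $s_X$.
\end{lemma}
\begin{proof}
Choose a root of each $(s_X,i)$. It belongs to $X$, so by pressing down, we may assume that it does not depend on $X$. Every subset of $K$ of size at most $\aleph_k$ is included in a member of $Z$, namely in any member closed under a function enumerating it on $\omega_k$. The sequence can now be chosen by recursion.
\end{proof}

\begin{definition}
A configuration $s$ is \emph{$\FF$-closed} iff every $[s(i)]$ is closed under $\FF$. A set $B\subseteq C(e)$ is \emph{stationary} iff it has an $\FF$-closed member for every countable family $\FF$ of finitary functions on $K$.
\end{definition}

\begin{lemma}\label{large}
Suppose that $B\subseteq C(e)$ is stationary. Then the following holds.
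\begin{parts}
\item Every function $B\to\omega$ is constant on a stationary set.
\item For all $i$ and $\FF$, there exists a twin sequence for $(e,i)$ consisting of $\FF$-closed members of $B$.
\item The set of those members of $C(e^{i,n})$ that are concatenations of $2^n$ members of $B$ is stationary.
\item The preimage of $B$ under any projection is stationary.
\end{parts}
\end{lemma}
\begin{proof}
Part (a) holds because a countable union of countable families is countable. For (b), note that the models $[s(i)]$, for $\FF$-closed $s\in B$, form a stationary set, and apply Lemma \ref{seq}. Part (c) follows from (b) and Corollary \ref{many}.

It suffices to verify (d) for a single step. For $\mathrm{twin}(i)$, we use (c). For $\mathrm{add}(k)$, take an $\FF$-closed $s\in B$ and a $k$-model $X\ni s$ closed under $\FF$. A constructible enumeration of $X$, with the prescribed onset, is the required node.
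\end{proof}

Since $C(\emptyset)$ is stationary, so is every $C(e)$.

\section{The Poset}\label{poset}

\begin{declaration}
We work in $L$ and we set $\Omega:=\omega_{\omega+2}$.
\end{declaration}

We define posets $\PP_\beta$ for $\beta\leq\Omega$ by recursion. Along the way, we choose for each $\alpha<\Omega$ a $\PP_\alpha$-name $\dot M_\alpha$ for a model of $\TT$ with universe $\omega$. Such models exist by Lemma \ref{Htheta}. The choice is specified after Lemma \ref{cc}.

\begin{notation}
Suppose that $s\in C(e)$, $M\models\TT$, and $x\in C(e)^M$. For a node $N=s(i)$, we write $x(N)$ for $x(i)$. By Corollary \ref{rigid}, this does not depend on the choice of $i$. For a finite sequence $\vec N$ of nodes of $s$, we write $x(\vec N)$ for the corresponding sequence in $M$.
\end{notation}

\begin{definition}
The poset $\PP_\beta$ consists of all $p=(e_p,s_p,w_p)$ satisfying the following.
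\begin{parts}
\item $e_p$ is a history and $s_p\in C(e_p)$.
\item $w_p$ is a finite set of triples $(\alpha,\vec N,b)$, where $\alpha<\beta$, $\vec N$ is a finite sequence of nodes of $s_p$, and $b<\omega$. We denote by $\supp(p)$ the set of the ordinals $\alpha$ that occur, and by $p\rest\gamma$ the result of keeping only the triples with $\alpha<\gamma$.
\item For each $\alpha\in\supp(p)$, we have that $p\rest\alpha\in\PP_\alpha$ and
\[p\rest\alpha\Vdash\text{``}\dot M_\alpha\models B(p,\alpha)\text{ is stationary''}.\]
Here $B(p,\alpha)$ is defined in $\dot M_\alpha$ as the set of all $x\in C(e_p)$ such that $x(\vec N)\in b$ whenever $(\alpha,\vec N,b)\in w_p$.\footnote{The integer $b$ is read as an element of $\dot M_\alpha$.}
\end{parts}
We let $q\leq p$ iff $w_q\supseteq w_p$, $e_q$ extends $e_p$, and some projection $C(e_q)\to C(e_p)$ maps $s_q$ to $s_p$. Finally, $\PP:=\PP_\Omega$.
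\end{definition}

If $\alpha\notin\supp(p)$, then $B(p,\alpha)$ is all of $C(e_p)$, which is also stationary. If $q\leq p$ and $x\in B(q,\alpha)$, then $x(s_p)\in B(p,\alpha)$.

\begin{lemma}\label{extend}
Suppose that $\alpha<\beta\leq\Omega$, $p\in\PP_\beta$, and $r\leq p\rest\alpha$ in $\PP_\alpha$. Then the following holds.
\begin{parts}
\item $(e_r,s_r,w_r\cup w_p)$ is a condition extending $r$ and $p$.
\item If $r$ forces that in $\dot M_\alpha$, the set $b$ is a stationary subset of $B(p,\alpha)$, then the same is true after adding the triple $(\alpha,s_p,b)$.
\end{parts}
\end{lemma}
\begin{proof}
Let $q$ be the triple in question and let $\pi$ be a projection mapping $s_r$ to $s_p$. We check the coordinates $\gamma\geq\alpha$ of $\supp(q)$ in increasing order. By induction, $q\rest\gamma$ is a condition below $p\rest\gamma$ and $r$. The set $B(q,\gamma)$ is $\pi^{-1}[B(p,\gamma)]$, except that in (b), $B(q,\alpha)$ is $\pi^{-1}[b]$. It is stationary by Lemma \ref{large}(d), applied in $\dot M_\gamma$.
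\end{proof}

Thus, $\PP_\alpha$ is a complete suborder of $\PP_\beta$. The case $\alpha=0$ shows that if $X$ is a $k$-model and $s_p\in X$, then $p$ has an extension obtained by adding a node $N_X$ with $[N_X]=X$. We fix such an extension and denote it by $p+X$.

\begin{lemma}\label{cc}
$\PP$ has size $\Omega$ and satisfies the $\Omega$-chain condition.
\end{lemma}
\begin{proof}
We have that $|K|<\Omega$. Among $\Omega$ many conditions, the $\Delta$-system lemma gives two with the same $e$ and $s$ and with the same triples at their common coordinates. By induction on coordinates, taking the union of their third components gives a common extension.
\end{proof}

Consequently, there are $\Omega$ many nice names for reals and each of them is a $\PP_\alpha$-name for some $\alpha<\Omega$. We choose the names $\dot M_\alpha$ by the usual bookkeeping, so that every model of $\TT$ with universe $\omega$ in $L^\PP$ is the value of one of them.

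The remaining arguments all use the following proposition.

\begin{proposition}\label{main}
Suppose that
\begin{parts}
\item $p\in\PP$ and $k<\omega$,
\item for each $k$-model $X\ni s_p$, we are given $q_X\leq p+X$ and $c(X)\in X$.
\end{parts}
Then there exist $e$, $i$, and $\langle X_\xi:\xi<\omega_{k+1}\rangle$ such that, writing $q_{X_\xi}=q_\xi=(e,s_\xi,w_\xi)$, the following holds.
\begin{enumerate}[label=(\roman*)]
\item $c(X_\xi)$ is constant, $s_\xi(i)=N_{X_\xi}$, and $\langle s_\xi\rangle_\xi$ is a twin sequence for $(e,i)$.
\item For $\alpha\in\supp(p)$, the definition of $B(q_\xi,\alpha)$ does not depend on $\xi$.
\item For each $n<\omega$, the triple
\[q:=\Big(e^{i,n},\ s_0\cat\cdots\cat s_{2^n-1},\ \bigcup_{\xi<2^n}w_\xi\Big)\]
is a common extension of the conditions $q_\xi$ for $\xi<2^n$.
\end{enumerate}
\end{proposition}
\begin{stepproof}
\item For stationarily many $X$, the history of $q_X$, a position of $N_X$ in it, and the value $c(X)$ are the same. Lemma \ref{seq} gives a sequence satisfying (i).

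\item We pass to a subsequence on which the sets $\supp(q_\xi)$ form a $\Delta$-system. Its kernel includes $\supp(p)$. When nodes are replaced by their positions, there are only countably many possibilities for the triples at the coordinates in the kernel. We thin out so that these agree, which gives (ii).

\item We verify that $q$ is a condition by induction on $\alpha\in\supp(q)$. We know that $q\rest\alpha$ is a condition below each $q_\xi\rest\alpha$. The ordinal $\alpha$ belongs to exactly one of the sets $\supp(q_\xi)$ or to all of them. In either case, the conditions concerned define one and the same set $B$, and $q\rest\alpha$ forces it to be stationary.

\item The set $B(q,\alpha)$ contains every member of $C(e^{i,n})$ which is a concatenation of members of $B$. It is stationary by Lemma \ref{large}(c), applied in $\dot M_\alpha$.
\end{stepproof}

\begin{corollary}\label{cards}
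$\PP$ preserves cardinals.
\end{corollary}
\begin{proof}
Suppose that $p$ forces $\dot f$ to map $\kappa_k$ onto $\kappa_{k+1}$. Choose $q_X\leq p+X$ and $c(X)<\kappa_k$ so that $q_X\Vdash\dot f(c(X))=X\cap\kappa_{k+1}$. Proposition \ref{main} gives compatible $q_0$ and $q_1$ with $c(X_0)=c(X_1)$ and $X_0\in X_1$. This is absurd, since $X_0\cap\kappa_{k+1}<X_1\cap\kappa_{k+1}$.

Hence, the cardinals up to $\aleph_\omega$ are preserved. So is $\aleph_{\omega+1}$, by Jensen's covering lemma. Lemma \ref{cc} covers the rest.
\end{proof}

\section{The Generic Ultrapower}\label{ult}

\begin{declaration}
We fix $\alpha<\Omega$ and an $L$-generic filter $G\subseteq\PP$. We let $M$ be the value of $\dot M_\alpha$, and we write $B(p)$ for $B(p,\alpha)$.
\end{declaration}

\begin{lemma}\label{decide}
Suppose that $p\in G$ and that $M\models h:C(e_p)\to\omega$. Then there exists $q\leq p$ in $G$ such that $\alpha\in\supp(q)$ and, in $M$, the function $x\mapsto h(x(s_p))$ is constant on $B(q)$.
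\end{lemma}
\begin{proof}
Let $r\leq p$ be any condition such that $r\rest\alpha$ forces the hypothesis on $h$. By Lemma \ref{large}(a), there are $b<\omega$ and an extension of $r\rest\alpha$ forcing that $b$ is a stationary subset of $B(r)$ on which the function is constant. Lemma \ref{extend}(b) lets us add the triple $(\alpha,s_r,b)$. The conclusion follows by genericity.
\end{proof}

\begin{definition}
A \emph{term} is a pair $\sigma=(\vec N,f)$, where $\vec N$ is a finite sequence of nodes of some condition in $G$ and $f$ is, in $M$, a function on $K^{|\vec N|}$. We write $\sigma(x)$ for $f(x(\vec N))$.

We say that $\phi(\sigma_1,\dots,\sigma_r)$ \emph{holds along} $G$ iff there exists $p\in G$ containing the nodes of these terms such that
\[M\models\forall x\in B(p),\ \phi(\sigma_1(x),\dots,\sigma_r(x)).\]
The structure $M^*$ consists of the terms, with equality and membership interpreted as holding along $G$.
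\end{definition}

\begin{lemma}\label{los}
A formula is true in $M^*$ if and only if it holds along $G$. The constant functions embed $M$ elementarily into $M^*$, and $M^*$ has no new natural numbers.
\end{lemma}
\begin{proof}
The filter $G$ is directed, the sets $B(p)$ are non-empty, and $B(q)$ projects into $B(p)$ for $q\leq p$. Together with Lemma \ref{decide}, this shows that holding along $G$ respects conjunction and negation. For the existential quantifier, Collection and the Well-ordering Principle give a function in $M$ that chooses a witness for each $x\in B(p)$. Paired with $s_p$, it yields a witnessing term. Finally, by Lemma \ref{decide}, a term for a natural number is equal along $G$ to a constant.
\end{proof}

The next two propositions give the two directions of correctness. In their proofs, we work below a condition and use the same symbols for the objects above and for their names.

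\begin{proposition}\label{lower}
For all $k<\omega$, the set $\omega_{k+1}^{M^*}$ has at least $\aleph_{k+1}$ members.
\end{proposition}
\begin{stepproof}
\item For a node $N$ of type $k$, let $\delta_N$ be a term satisfying $\delta_N(x)=[x(N)]\cap\omega_{k+1}$. It is a member of $\omega_{k+1}^{M^*}$.

\item Suppose that $p$ forces $\dot f$ to map $\omega_k$ onto the members of $\omega_{k+1}^{M^*}$. Choose $q_X\leq p+X$ and $c(X)<\omega_k$ so that $q_X\Vdash\dot f(c(X))=\delta_{N_X}$.

\item Let $q$ be given by Proposition \ref{main} for $n=1$. It forces that $\delta_{N_{X_0}}=\delta_{N_{X_1}}$. However, every $x\in C(e^{i,1})$ satisfies in $M$ that $x(N_{X_0})\in[x(N_{X_1})]$. Hence, $q$ forces that $\delta_{N_{X_0}}<\delta_{N_{X_1}}$, a contradiction.
\end{stepproof}

\begin{proposition}\label{upper}
Suppose that $R\in M^*$, $n\geq1$, and $k<\omega$. If there exists in $L[G]$ an $(R,n)$-homogeneous set of size $\aleph_{k+1}$, then $M^*$ satisfies that there is one.
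\end{proposition}
\begin{stepproof}
\item\label{assume} Let us suppose not, and let $R=(\vec N,g)$. There exist a name $\dot Y$ and a condition $p$ containing the nodes $\vec N$, with $\alpha\in\supp(p)$, such that $p$ forces the following.
\begin{parts}
\item $\dot Y$ is $(R,n)$-homogeneous and has size $\aleph_{k+1}$.
\item In $M$, for no $x\in B(p)$ does there exist a $(g(x(\vec N)),n)$-homogeneous set of size $\aleph_{k+1}$.
\end{parts}

\item Let $X\ni s_p$ be a $k$-model. At most $\aleph_k$ terms have all their nodes in $X$. Hence, there exist $q_X\leq p+X$ and $\sigma_X=(\vec N_X,f_X)$, with the nodes $\vec N_X$ in $q_X$, such that $q_X$ forces that $\sigma_X$ belongs to $\dot Y$ and differs in $M^*$ from every term with all its nodes in $X$.

\item Let $c(X)$ record the integer $f_X$ and the positions of $\vec N_X$ and of $\vec N$ in the configuration of $q_X$. We apply Proposition \ref{main}. Let $(f,\vec\imath,\vec\jmath\,)$ be the constant value of $c$, and let $q$ be the common extension of $q_0,\dots,q_{2^n-1}$ that the proposition provides.

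\item\label{forced} For $\xi<\eta$, the nodes of $q_\xi$ belong to $X_\eta$. Thus, $q$ forces that the terms $\sigma_{X_\xi}$ for $\xi<2^n$ are pairwise distinct and form an $(R,n)$-homogeneous set.

\item Let $B$ be the common value of the sets $B(q_\xi)$. Then $B(q)$ consists of all
\[x=x_0\cat\cdots\cat x_{2^n-1}\in C(e^{i,n})\]
with every $x_\xi\in B$. In $M$, let us call such an $x$ \emph{good} iff the value $R_x:=g(x_\xi\circ\vec\jmath\,)$ does not depend on $\xi$, and the values $f(x_\xi\circ\vec\imath\,)$ are pairwise distinct and form an $(R_x,n)$-homogeneous set.

\item \textbf{Claim.} $q\rest\alpha$ forces that in $M$, the members of $B(q)$ which are not good form a non-stationary set.

\emph{Proof.} Otherwise, Lemma \ref{extend}(b) gives $r\leq q$ forcing that $x(s_q)$ is not good for any $x\in B(r)$. On the other hand, the positions $\vec\jmath$ carry the same nodes $\vec N$ in each $s_\xi$. So by \ref{forced} and Lemma \ref{los}, $q$ forces that ``$x(s_q)$ is good'' holds along the generic filter. This contradiction proves the claim.

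\item Let us pass to a generic extension by a filter containing $q$, and work inside the corresponding $M$. By the claim, there exists $\FF$ such that every $\FF$-closed member of $B(q)$ is good. By Lemma \ref{large}(b), there exists a twin sequence $\langle y_\xi:\xi<\omega_{k+1}\rangle$ for $(e,i)$ consisting of $\FF$-closed members of $B$.

\item By Corollary \ref{many}, any $2^n$ members of this sequence concatenate to an $\FF$-closed member of $B(q)$, which is therefore good. Since $2^n\geq\max\{2,n\}$, the value $g(y_\xi\circ\vec\jmath\,)$ does not depend on $\xi$, and
\[\{f(y_\xi\circ\vec\imath\,):\xi<\omega_{k+1}\}\]
is a homogeneous set for it of size $\aleph_{k+1}$.

\item Since $y_0\in B(q_0)$ and $q_0\leq p$, this contradicts \ref{assume}(b).
\end{stepproof}

\begin{proof}[Proof of Theorem \ref{C}]
Every countable model of $\TT$ in $L[G]$ is isomorphic to the value $M$ of some $\dot M_\alpha$. By Lemma \ref{los}, $M^*$ is an elementary extension with no new natural numbers. If $M^*$ satisfies that a set has size $\aleph_{k+1}$, then that set has at least $\aleph_{k+1}$ members, by Proposition \ref{lower}. This gives one direction of correctness, and Proposition \ref{upper} gives the other.
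\end{proof}

\section{Compactness and Completeness}\label{logic}

\begin{declaration}
We work in $L[G]$.
\end{declaration}

By Corollary \ref{cards} and Lemma \ref{Htheta}, we have that $H_\theta\models\TT$ for all sufficiently large regular $\theta$. Such an $H_\theta$ evaluates $\LL_{\omega_1}$-formulas correctly in the structures that it contains.

A structure $\mathfrak A$ in a model $M\models\TT$ determines an actual structure $\mathfrak A^M$, whose elements are the $M$-members of the universe of $\mathfrak A$.

\begin{lemma}\label{truth}
Suppose that
\begin{parts}
\item $M\models\TT$ is correct,
\item either $\phi$ is a sentence of $\LL$, or $\phi$ is a sentence of $\LL_{\omega_1}$ and $M$ is an $\omega$-model containing a real that codes it,
\item $M\models$ ``$\mathfrak A\models\phi$''.
\end{parts}
Then $\mathfrak A^M\models\phi$.
\end{lemma}
\begin{proof}
We show by induction on the subformulas of $\phi$ that truth in $\mathfrak A^M$ agrees with truth in $\mathfrak A$ as computed by $M$. For $Q^n_k\vec x\,\psi$, we apply correctness to the set $R\in M$ of the tuples that satisfy $\psi$ according to $M$. For a countable conjunction, we use that $M$ has no nonstandard indices.
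\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\Gamma$ be a countable $\LL$-theory. Add to the language of set theory constants for the universe of a structure $\mathfrak A$ and for the interpretations of the symbols of $\Gamma$. Let $\TT_\Gamma$ be $\TT$ together with the assertions that these constants are of the appropriate kinds and that $\mathfrak A\models\phi$, for each $\phi\in\Gamma$.

If $\Gamma$ has a model, then some $H_\theta$ expands to a model of $\TT_\Gamma$. Conversely, if $\TT_\Gamma$ is consistent, then it has a countable model. By Theorem \ref{C}, it has a correct model, and by Lemma \ref{truth}, $\Gamma$ has a model. We have shown that
\[\Gamma\text{ has a model}\iff\TT_\Gamma\text{ is consistent}.\]
Part (a) now follows from first-order compactness. For (b), a sentence $\phi$ is valid if and only if the recursive theory $\TT_{\{\neg\phi\}}$ is inconsistent.
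\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\phi$ be a sentence of $\LL_{\omega_1}$ coded by a real $z$. Consider the statement
\begin{quote}
$(\ast)$ there exists a countable $\omega$-model of $\TT$ which contains $z$ and satisfies that $\phi$ has a model.
\end{quote}
If $\phi$ has a model, then a countable elementary submodel of some $H_\theta$ witnesses $(\ast)$. Conversely, by Theorem \ref{C}, a witness to $(\ast)$ has a correct elementary extension which is again an $\omega$-model. By Lemma \ref{truth}, $\phi$ then has a model. Since $(\ast)$ is $\Sigma^1_1$ in $z$, this proves (a).\footnote{More precisely, the set in (a) is the trace of a $\Sigma^1_1$ set on the set of codes of sentences. As usual, being a code is itself a $\Pi^1_1$ condition, and ``analytic'' is understood relative to it.}

For (b), suppose that $\phi$ has a model in an outer model $W\models\ZFC$ with the same $\aleph_n$'s. Lemma \ref{Htheta} applies in $W$, so $(\ast)$ holds in $W$. By $\Sigma^1_1$-absoluteness, it holds in $L[G]$.
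\end{proof}

We close with the statement for $L_{\omega_1\omega}$ itself. Its case $\alpha=1$ holds in $\ZFC$ by Keisler's theorem.

\begin{corollary}
Let $\alpha\leq\omega$. Then in $L[G]$, having a model of size $\aleph_\alpha$ is a $\Sigma^1_1$ property of (codes of) $L_{\omega_1\omega}$-sentences. It is absolute between $L[G]$ and every outer model with the same $\aleph_n$'s.
\end{corollary}
\begin{proof}
By the L\"owenheim--Skolem theorem, $\phi$ has a model of size $\aleph_\alpha$ if and only if it has an infinite model satisfying $Q^1_kx\,(x=x)$ for all finite $k$ with $1\leq k\leq\alpha$. This is the satisfiability of a sentence of $\LL_{\omega_1}$, so Theorem \ref{B} gives the complexity and the downward absoluteness. For the upward absoluteness, a model of $\phi$ remains a model of $\phi$ of the same size.
\end{proof}

\begin{thebibliography}{FHK13}

\bibitem[AM15]{AM15} D.~Asper\'o and M.~A. Mota. Forcing consequences of PFA together with the continuum large. \emph{Trans. Amer. Math. Soc.}, 367:6103--6129, 2015.

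\bibitem[AS93]{AS93} U.~Abraham and S.~Shelah. A $\Delta^2_2$ well-order of the reals and incompactness of $L(Q^{MM})$. \emph{Ann. Pure Appl. Logic}, 59:1--32, 1993.

\bibitem[FHK13]{FHK13} S.-D. Friedman, T.~Hyttinen, and M.~Koerwien. The nonabsoluteness of model existence in uncountable cardinals for $L_{\omega_1,\omega}$. \emph{Notre Dame J. Form. Log.}, 54:137--151, 2013.

\bibitem[HLS93]{HLS93} B.~Hart, C.~Laflamme, and S.~Shelah. Models with second order properties V: A general principle. \emph{Ann. Pure Appl. Logic}, 64:169--194, 1993.

\bibitem[Hut76]{Hut76} J.~E. Hutchinson. Model theory via set theory. \emph{Israel J. Math.}, 24:286--304, 1976.

\bibitem[Kei70]{Kei70} H.~J. Keisler. Logic with the quantifier ``there exist uncountably many''. \emph{Ann. Math. Logic}, 1:1--93, 1970.

\bibitem[KM68]{KM68} H.~J. Keisler and M.~Morley. Elementary extensions of models of set theory. \emph{Israel J. Math.}, 6:49--65, 1968.

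\bibitem[Lar04]{Lar04} P.~B. Larson. \emph{The Stationary Tower}. University Lecture Series 32, American Mathematical Society, 2004.

\bibitem[Mit10]{Mit10} W.~J. Mitchell. The covering lemma. In \emph{Handbook of Set Theory}, pages 1497--1594. Springer, 2010.

\bibitem[MM77]{MM77} M.~Magidor and J.~Malitz. Compact extensions of $L(Q)$ (part 1a). \emph{Ann. Math. Logic}, 11:217--261, 1977.

\bibitem[MS17]{MS18} D.~Milovich and I.~Souldatos. Non-absoluteness of model existence at $\aleph_\omega$. \emph{arXiv:1706.04238}, 2017.

\bibitem[Nee14]{Nee14} I.~Neeman. Forcing with sequences of models of two types. \emph{Notre Dame J. Form. Log.}, 55:265--298, 2014.

\bibitem[She83]{She83} S.~Shelah. Models with second order properties IV. A general method and eliminating diamonds. \emph{Ann. Pure Appl. Logic}, 25:183--212, 1983.

\bibitem[She05]{She05} S.~Shelah. The pair $(\aleph_n,\aleph_0)$ may fail $\aleph_0$-compactness. In \emph{Logic Colloquium '01}, Lect. Notes Log. 20, pages 402--433. Association for Symbolic Logic, 2005.

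\bibitem[SV06]{SV06} S.~Shelah and J.~V\"a\"an\"anen. Recursive logic frames. \emph{Math. Log. Q.}, 52:151--164, 2006.

\bibitem[Tod84]{Tod84} S.~Todor\v cevi\'c. A note on the proper forcing axiom. In \emph{Axiomatic Set Theory}, Contemp. Math. 31, pages 209--218. American Mathematical Society, 1984.

\end{thebibliography}
\end{document}
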